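\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\ot}{\otimes}
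\newcommand{\op}{^{\rm op}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\bet}{\beta_1^{(2)}}
\newcommand{\m}{\mathrm{m}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\begin{center}
{\LARGE\bf Unique Cartan decomposition for groups with positive first $\ell^2$-Betti number and for relatively hyperbolic groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that the II$_1$ factor $\rL^\infty(X)\rtimes\Gamma$ of an arbitrary free ergodic probability measure preserving action has a unique Cartan subalgebra, up to unitary conjugacy, whenever $\Gamma$ has positive first $\ell^2$-Betti number. This settles the degree one case of a conjecture of Popa and Vaes. It follows that the first $\ell^2$-Betti number of the acting group is an invariant of all group measure space II$_1$ factors. We obtain the same uniqueness for all non-elementary relatively hyperbolic groups, with no condition on the peripheral subgroups. This comes from a theorem about actions on fine hyperbolic graphs, which also covers amalgamated free products.
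\end{abstract}

\section{Introduction}

A free ergodic probability measure preserving (p.m.p.) action $\Gamma\actson(X,\mu)$ gives rise to the II$_1$ factor $M=\rL^\infty(X)\rtimes\Gamma$. In it, $\rL^\infty(X)$ is a \emph{Cartan subalgebra}: it is maximal abelian and its normalizer generates $M$. The inclusion $\rL^\infty(X)\subset M$ carries the same information as the orbit equivalence relation \cite{FM}. So orbit equivalence invariants become invariants of $M$ once we know that $M$ has no other Cartan subalgebra, up to unitary conjugacy. A group is called \emph{Cartan-rigid} if this holds for all its free ergodic p.m.p.\ actions.

Ozawa and Popa \cite{OP} proved the first uniqueness theorem, for profinite actions of free groups. The first theorem about arbitrary actions is due to Popa and Vaes \cite{PV09}. It concerns a family $\cG$ of amalgamated free products $\Gamma_1*_\Sigma\Gamma_2$, where $\Sigma$ is amenable and $\Gamma_1$ has a rigidity property. It gives uniqueness among those Cartan subalgebras that come from a group measure space decomposition. In \cite{CP,Va10,Io11}, the splitting of $\Gamma$ was replaced by the condition $\bet(\Gamma)>0$, while a rigidity assumption on the group or the action remained.

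Popa and Vaes then proved that weakly amenable groups with $\bet(\Gamma)>0$ are Cartan-rigid \cite{PV11}, as are non-elementary hyperbolic groups \cite{PV12}. They conjectured in \cite{PV11} that every group with a non-zero $\ell^2$-Betti number in some degree $n\geq1$ is Cartan-rigid. Ioana \cite{Io12} and Vaes \cite{Va13} treated amalgamated free products and HNN extensions over weakly malnormal subgroups, by a reduction to \cite{PV11}. For relatively hyperbolic groups, uniqueness results were obtained under assumptions on the peripheral subgroups, see \cite{CIK} and the recent article \cite{CTY}.

In this paper we give two methods that need neither weak amenability nor rigidity.

\subsection{Statements of main results}

\begin{theorem}[See Theorem \ref{thm.main}]\label{thm.A}
Let $\Gamma$ be a countable group with $\bet(\Gamma)>0$ and let $\Gamma\actson(X,\mu)$ be any free ergodic p.m.p.\ action. Every Cartan subalgebra of $\rL^\infty(X)\rtimes\Gamma$ is unitarily conjugate to $\rL^\infty(X)$.
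\end{theorem}

This applies, for instance, to the finitely generated torsion groups of \cite{Os09}, which do not split.

\begin{theorem}[See Theorem \ref{thm.main}]\label{thm.B}
The same conclusion holds for every countable group that is not virtually cyclic and is hyperbolic relative to a finite family of proper subgroups.
\end{theorem}

Theorem \ref{thm.B} is deduced from Theorem \ref{thm.graph}, on groups acting on uniformly fine hyperbolic graphs. For trees, that theorem gives a new proof of the Cartan-rigidity theorem of \cite{Io12}. Thus Theorem \ref{thm.main}, which also deals with direct products and amplifications, contains the main theorem of \cite{PV09}.

\begin{corollary}\label{cor.betti}
Let $\Gamma\actson X$ and $\Lambda\actson Y$ be free ergodic p.m.p.\ actions of arbitrary infinite countable groups. If $\rL^\infty(Y)\rtimes\Lambda\cong(\rL^\infty(X)\rtimes\Gamma)^t$, then $\bet(\Lambda)=\bet(\Gamma)/t$. In particular, $\rL^\infty(X)\rtimes\Gamma$ has trivial fundamental group whenever $0<\bet(\Gamma)<\infty$.
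\end{corollary}

\begin{corollary}\label{cor.none}
Let $\Gamma$ be an ICC group as in Theorem \ref{thm.A} or \ref{thm.B}. For every finite factor $Q$ with separable predual, $Q\,\overline\ot\,\rL(\Gamma)$ has no Cartan subalgebra. In particular, $\rL(\Gamma)$ has none.
\end{corollary}

Two natural statements go beyond these results, and we do not prove them. One is the conjecture of \cite{PV11} in degrees $n\geq2$, for which we only cover direct products. The other is Cartan-rigidity of all acylindrically hyperbolic groups.

\subsection{Comments on the proofs}

Let $B$ be a Cartan subalgebra of $M=A\rtimes\Gamma$. In \cite{PV11}, weak amenability serves to establish a relative version of the weak compactness of \cite{OP}. For Theorem \ref{thm.A}, we get weak compactness from the $1$-cocycle itself.

An unbounded $1$-cocycle into $\ell^2(\Gamma)$ defines a Gaussian deformation (see \cite{PS}), that is, a family of $M$-$M$-bimodules built from the Bernoulli shift. As an $M$-$B$-bimodule, each of them has an absolutely continuous part, which is induced from $A$, and a singular part. The key Lemma \ref{lem.indep} says that singular vectors are independent of the Bernoulli shift. This forces at least half of the deformation to be absolutely continuous. We then conclude with the standard form technique of \cite{PV11} and a proper proximality argument in the spirit of \cite{BIP,Di}.

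Lemma \ref{lem.indep} is modeled on the relation between singular spectrum and zero entropy (cf.\ \cite{Ha}). Its proof adapts the barrier method of \cite{BSS}, in an online form as in \cite{CMP}.

For Theorem \ref{thm.B} there may be no deformation, since $\Gamma$ can have property (T). We use instead that, for suitable boundary functions $f,h$ and for $g$ large, the function
$$s\mapsto\bigl(f(s)-f(g)\bigr)\bigl(h(g^{-1}s)-h(g^{-1})\bigr)$$
is small. On a tree, this is a form of the Cotlar identity of Mei and Ricard \cite{MR}. If $B$ does not embed into a vertex algebra, it implies that all $B$-central states on a boundary C$^*$-algebra overlap uniformly with one fixed functional. Averaging over the normalizer of $B$ then produces an invariant mean, which cannot exist. Operator norms are controlled by Schur multipliers, following \cite{Oz} and \cite{PV09}.

\section{Preliminaries}

Groups are countable and tracial von Neumann algebras have separable predual. Throughout the paper, $\Gamma\actson(A,\tau)$ is a trace preserving action, $M=A\rtimes\Gamma$, and $B\subset M$ is an \emph{amenable regular} von Neumann subalgebra. Regularity means that the normalizer $\cN_M(B)$ generates $M$.

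\subsection{Crossed products and multipliers}

We write $x=\sum_gx_gu_g$ for $x\in M$ and call $\{g\mid x_g\neq0\}$ the support of $x$. Let $M_0$ be the $*$-algebra of finitely supported elements and $M_r=A\rtimes_r\Gamma$ its norm closure. A function $f\in\ell^\infty(\Gamma)$ acts on $\rL^2(M)$ by $f\cdot x=\sum_gf(g)x_gu_g$. This operator commutes with the left and right actions of $A$, and $u_g^*fu_g=f(g\,\cdot\,)$.

A \emph{hyperstate} is a state on $\BB(\rL^2(M))$ that extends $\tau$. Amenability of $B$ is used through the following two facts \cite{Co,EL}. There exists a $B$-central hyperstate, and every $M$-$B$-bimodule is a representation of $M_r\ot_{\min}B\op$.

The \emph{Schur norm} of a kernel $k(x,y)$ is the infimum of $\sup_x\|\alpha(x)\|\sup_y\|\beta(y)\|$ over all Hilbert space factorizations $k(x,y)=\langle\alpha(x),\beta(y)\rangle$. It is submultiplicative and does not increase under a substitution in either variable. For a block diagonal kernel, it is the supremum of the norms of the blocks. If $\psi(g^{-1}h)$ has Schur norm $C$, then $\m_\psi:x\mapsto\psi\cdot x$ has norm at most $C$ on $M$.

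\subsection{Intertwining by bimodules}\label{sec.intertwine}

Following \cite{Po03}, we write $B\prec_MQ$ if there is no sequence $b_n\in\cU(B)$ with $\|E_Q(xb_ny)\|_2\to0$ for all $x,y\in M$. If $B\not\prec_MQ_i$ for countably many subalgebras $Q_i$, one sequence works for all of them \cite[Remark 3.3]{Va07}. Two Cartan subalgebras $A,B$ of a II$_1$ factor with $B\prec_MA$ are unitarily conjugate \cite[Theorem A.1]{Po01}.

By \cite[Proposition 6]{HPV}, every subgroup $\Lambda<\Gamma$ has an associated projection $z(\Lambda)\in M\cap(A\rtimes\Lambda)'$. It is non-zero if and only if $B\prec_MA\rtimes\Lambda$, and
\begin{equation}\label{eq.z}
z(g\Lambda g^{-1})=u_gz(\Lambda)u_g^*\;,\qquad z(\Lambda\cap\Lambda')=z(\Lambda)z(\Lambda')\;.
\end{equation}
If $\Gamma=\Gamma_1*_\Sigma\Gamma_2$ with $\Gamma_1\neq\Sigma\neq\Gamma_2$, then $z(\Sigma)$ is central in $M$ \cite[Proposition 8]{HPV}.

\subsection{Standard forms}

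In the standard form $\rL^2(N)$ of a von Neumann algebra $N$, every $\vphi\in N_*^+$ is implemented by a unique vector $\xi_\vphi$ in the positive cone. We have the Powers-St{\o}rmer inequality $\|\xi_\vphi-\xi_\psi\|^2\leq\|\vphi-\psi\|$. Every automorphism has a canonical unitary implementation, which commutes with the modular conjugation $J$ \cite{Haa}.

If $N=N_0\rtimes\Gamma$, then $\rL^2(N)=\bigoplus_gu_g\rL^2(N_0)$. This defines an action of $\ell^\infty(\Gamma)$ that commutes with $N_0$ and $JN_0J$, and that satisfies
$$u_g^*fu_g=f(g\,\cdot\,)\quad\text{and}\quad Ju_gJ\,f\,Ju_g^*J=f(\,\cdot\,g)\;.$$
An automorphism of $N_0$ commuting with $\Gamma$ extends to $N$. The canonical implementation of the extension commutes with $\ell^\infty(\Gamma)$.

\section{Two independence lemmas}

\begin{lemma}\label{lem.barrier}
Let $P_1,\ldots,P_n$ be mutually orthogonal projections on a Hilbert space. Let $K$ be a positive invertible operator with $\|P_kK^{-1}P_k\|\leq\kappa$ for all $k$. Let $y_1,\ldots,y_n$ be independent random variables with mean zero, taking finitely many values in $[-1,1]$. For every $0<\eps\leq1$, there are random projections $e_k\leq P_k$ such that
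$$\E(e_k)\leq\frac{8\kappa}{\eps}P_k\qquad\text{and}\qquad\sum_ky_kP_k\leq K+\eps+\sum_ke_k\;.$$
\end{lemma}

\begin{proof}
Put $\theta=\eps/8$ and $K_0=K$. We define inductively positive invertible operators $K_k$ that only depend on $y_1,\ldots,y_k$. Given $K_{k-1}$, write $G=K_{k-1}^{-1}$ and put
$$e_k=1_{(\theta,\infty)}(P_kGP_k)\;,\quad q_k=P_k-e_k\;,\quad s=\eps-y_k\;,\quad K_k=K_{k-1}+sq_k\;.$$
The operator $h=q_kGq_k$ satisfies $0\leq h\leq\theta$. Hence $q_k\leq\theta K_{k-1}$. Since $-1\leq s\leq2$, the operator $K_k$ is positive and invertible. One checks by multiplying out that
$$K_k^{-1}=G-Gq_k\,s(1+sh)^{-1}q_kG\;.$$
Now $s(1+sh)^{-1}=s-s^2h(1+sh)^{-1}\geq s-8\theta=-y_k$. So $K_k^{-1}\leq G+y_kGq_kG$.

Since $y_k$ has mean zero and is independent of $Gq_kG$, we get $\E(K_k^{-1})\leq\E(K_{k-1}^{-1})\leq\cdots\leq K^{-1}$. As $e_k\leq\theta^{-1}P_kK_{k-1}^{-1}P_k$, the first inequality of the lemma follows. The second follows from $K_n\geq0$ and $y_ke_k\leq e_k$.
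\end{proof}

We now define the singular part of a bimodule. Put
$$\cC=A\ot_{\min}B\op\quad\text{and}\quad\cD=\cC\rtimes_r\Gamma=M_r\ot_{\min}B\op\;,$$
with canonical conditional expectation $E:\cD\to\cC$. Let $p_0\in\cC^{**}$ be the largest central projection for which the maps $A\to\cC^{**}p_0$ and $B\op\to\cC^{**}p_0$ are normal. It is $\Gamma$-invariant and hence central in $\cD^{**}$. Put
$$N_0=\cC^{**}p_0\quad\text{and}\quad N=N_0\rtimes\Gamma\;.$$
Then $M\subset N$ is a von Neumann subalgebra that commutes with $B\op\subset N_0$. Let $p_1\in\cD^{**}$ be the central projection with $\cD^{**}p_1=\cC^{**}\rtimes\Gamma$. So $\cD^{**}p_0p_1=N$.

Every $M$-$B$-bimodule $\cH$ is a normal $\cD^{**}$-module on which $p_0$ acts as the identity. We call $p_1\cH$ its \emph{absolutely continuous part} and $(1-p_1)\cH$ its \emph{singular part}. The absolutely continuous part is a normal $N$-module.

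For $v\in\cN_M(B)$, let $\beta_v$ be the automorphism of $\cD$ that fixes $M_r$ and maps $b\op$ to $(vbv^*)\op$. It preserves $p_0$ and $p_1$, and it defines an automorphism of $N$ that fixes $M$ pointwise. On an $M$-$M$-bimodule, $\beta_v$ is implemented by $\xi\mapsto\xi v^*$. Since $B$ is regular, \emph{both parts of an $M$-$M$-bimodule are $M$-$M$-subbimodules}.

Let $\Omega=\Omega_0^\Gamma$ be a product probability space. Denote by $\sigma_g$ the Bernoulli shift, acting on $\rL^2(\Omega)$. Let $\rho$ be a unitary representation of the form $\rho(g)=\omega(g)\sigma_g$, where $\omega(g)\in\cU(\rL^\infty(\Omega))$. Define the $M$-$M$-bimodule $\cH^\rho=\rL^2(M)\ot\rL^2(\Omega)$, on which $au_g$ acts on the left by $au_g\ot\rho(g)$, and $M$ acts on the right on the first tensor factor.

\begin{lemma}\label{lem.indep}
Let $P$ be the projection of $\cH^\rho$ onto its singular part. Then
$$P(1\ot y)P=\Bigl(\int_\Omega y\Bigr)P\quad\text{for all}\;\;y\in\rL^\infty(\Omega)\;.$$
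\end{lemma}

\begin{proof}
We may assume that $y$ has mean zero, takes finitely many values in $[-1,1]$, and only depends on the coordinates in a non-empty finite set $S\subset\Gamma$. Put $m=|S|^2$. Replacing $y$ by $-y$ and using polarization, it suffices to prove that $\langle(1\ot y)\eta,\eta\rangle\leq0$ for every singular unit vector $\eta$.

By Fell's absorption principle, $du_g\mapsto du_g\ot\rho(g)$, $d\in\cC$, extends to a $*$-homomorphism $\cD\to\cD\ot_{\min}\BB(\rL^2(\Omega))$. Composing with a representation $\pi$ of $\cD$ on $H$ gives a representation $\pi^\rho$ on $H\ot\rL^2(\Omega)$. For $H=\rL^2(M)$, this is $\cH^\rho$.

Let $0<\eps\leq1$ and $\lambda>0$. Let $r\in\cD$ satisfy $0\leq r\leq1$ and $\|E(r)\|\leq\eps/\lambda$. We claim that
\begin{equation}\label{eq.quad}
\begin{split}
\langle(1\ot y)\eta,\eta\rangle\leq{}&m\lambda\langle\pi^\rho(1-r)\eta,\eta\rangle+2m\eps\|\eta\|^2\\
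&+2\|\eta-\eta'\|^2+\frac{32n}{\lambda\eps}\sum_{j=1}^n\|\xi_j\|^2
\end{split}
\end{equation}
for every $\pi$, every $\eta\in H\ot\rL^2(\Omega)$ and every $\eta'=\sum_{j=1}^n\xi_j\ot\phi_j$ with $\|\phi_j\|_\infty\leq1$.

By continuity, we may assume that $\eta$ is also a finite sum of elementary tensors. Fix the $\rL^2(\Omega)$-components of $\eta$ and $\eta'$. Then \eqref{eq.quad}, for all choices of the $H$-components, states that $\pi$ maps a certain matrix over $\cD$ to a positive operator. This matrix does not depend on $\pi$. So it suffices to prove \eqref{eq.quad} for a faithful regular representation $\pi$ on $H=\ell^2(\Gamma)\ot H_0$. Let $P_k$ be the projection onto $\delta_k\ot H_0$. We may assume that all vectors are supported on a finite set $F\subset\Gamma$.

The unitary $W=\sum_kP_k\ot\rho(k)$ satisfies
$$W^*\pi^\rho(r)W=\pi(r)\ot1\quad\text{and}\quad W^*(1\ot y)W=\sum_kP_k\ot y_k\;,$$
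where $y_k=\sigma_{k^{-1}}(y)$ only depends on the coordinates in $k^{-1}S$. Each set $k^{-1}S$ meets fewer than $m$ of the others. So we can partition $F$ into $m$ classes such that the $y_k$ within each class are independent.

Put $K=\eps+\lambda\pi(1-r)$. By convexity, $K^{-1}\leq\eps^{-1}\pi(r)+\lambda^{-1}$, and so $\|P_kK^{-1}P_k\|\leq2/\lambda$. Apply Lemma \ref{lem.barrier} to each class and add up. We get a projection $e=\sum_{k\in F}e_k$ on $\rL^2(\Omega,H)$, with $e_k\leq P_k$ and $\E(e_k)\leq16(\lambda\eps)^{-1}P_k$, such that
$$\sum_{k\in F}P_k\ot y_k\leq m(K+\eps)\ot1+e\;.$$
Since $|\rho(k)^*\phi_j|\leq1$, we have
$$\|eW^*(\xi_j\ot\phi_j)\|^2\leq\sum_k\E\bigl(\|e_k\xi_j\|^2\bigr)\leq\frac{16}{\lambda\eps}\|\xi_j\|^2\;.$$
Finally, $\|eW^*\eta\|^2\leq2\|\eta-\eta'\|^2+2\|eW^*\eta'\|^2$. This proves \eqref{eq.quad}.

Now let $\eta\in\cH^\rho$ be a singular unit vector and fix $\eps$. First choose $\eta'$ with $\|\eta-\eta'\|^2\leq\eps$. Then choose $\lambda$ such that the last term of \eqref{eq.quad} is at most $\eps$. By the Kaplansky density theorem, there is a net $r_i\in\cD$ with $0\leq r_i\leq1$ that converges weak$^*$ to $1-p_1$. For every state $\psi$ on $\cC$, the state $\psi\circ E$ is supported by $p_1$. So $E(r_i)\to0$ weakly in $\cC$. Also $\langle\pi^\rho(1-r_i)\eta,\eta\rangle\to0$. By Mazur's theorem, some convex combination $r$ of the $r_i$ satisfies
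$$\|E(r)\|\leq\eps/\lambda\quad\text{and}\quad\langle\pi^\rho(1-r)\eta,\eta\rangle\leq\eps/\lambda\;.$$
Then \eqref{eq.quad} gives $\langle(1\ot y)\eta,\eta\rangle\leq(3m+3)\eps$. Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

\section{Groups with positive first $\ell^2$-Betti number}

\begin{theorem}\label{thm.betti}
If $\bet(\Gamma)>0$, then $B\prec_MA$.
\end{theorem}

By \cite{PT}, the assumption means that $\Gamma$ is non-amenable and admits an unbounded $1$-cocycle $c:\Gamma\to\ell^2_\R(\Gamma)$ into the left regular representation. We fix such a cocycle.

\subsection{The Gaussian deformation is not singular}

Let $\Omega=\R^\Gamma$, with the coordinates $\gamma_k$ being independent standard Gaussians. For $t>0$, put
$$\omega_t(g)=\exp\Bigl(it\sum_kc(g)(k)\,\gamma_k\Bigr)\quad\text{and}\quad\rho_t(g)=\omega_t(g)\sigma_g\;.$$
Then $\rho_t$ is a unitary representation and $\int\omega_t(g)=\exp(-t^2\|c(g)\|^2/2)$. The vector $\Xi=1\ot1\in\cH^{\rho_t}$ satisfies $\|x\Xi\|=\|x\|_2$ and
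$$\|x\Xi-\Xi x\|^2=\sum_g\|x_g\|_2^2\,\|\omega_t(g)-1\|_2^2\quad\text{for all}\;\;x\in M\;.$$
The right hand side tends to $0$ as $t\to0$. Let $\xi_t=p_1\Xi$ be the absolutely continuous part of $\Xi\in\cH^{\rho_t}$.

\begin{lemma}\label{lem.half}
We have $\|\xi_t\|^2\geq1/2$ for all $t>0$.
\end{lemma}

\begin{proof}
The projection $P$ onto the singular part is $M$-$M$-bimodular, and $u_g\Xi u_g^*=(1\ot\omega_t(g))\Xi$. Writing $\Xi=P\Xi+\xi_t$, Lemma \ref{lem.indep} gives
$$\|P\Xi\|=\|P(1\ot\omega_t(g))\Xi\|\leq e^{-t^2\|c(g)\|^2/2}\|P\Xi\|+\|\xi_t\|\;.$$
Since $c$ is unbounded, $\|P\Xi\|\leq\|\xi_t\|$.
\end{proof}

\subsection{A mean on $\Gamma$}

\begin{lemma}\label{lem.mean}
If $B\not\prec_MA$, there is a state $m$ on $\ell^\infty(\Gamma)$ that vanishes on $c_0(\Gamma)$ and has the following property. Whenever $f\in\ell^\infty(\Gamma)$ satisfies
\begin{equation}\label{eq.right}
m\bigl(|f(k\,\cdot\,h)-f(k\,\cdot\,)|\bigr)=0\quad\text{for all}\;\;k,h\in\Gamma\;,
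\end{equation}
we have $m(f(k\,\cdot\,))=m(f)$ for all $k\in\Gamma$.
\end{lemma}

\begin{proof}
The unit vector $\xi_t/\|\xi_t\|$ defines a normal state on $N$. Let $\eta_t\in\rL^2(N)$ be the positive vector that implements it. Let $\vphi$ be a weak$^*$ limit point, as $t\to0$, of the vector states of $\eta_t$ on $\BB(\rL^2(N))$. Let $\zeta$ be the GNS vector of $\vphi$, and let $m$ be the restriction of $\vphi$ to $\ell^\infty(\Gamma)$.

For $v\in\cN_M(B)$, let $U_v$ be the canonical implementation of $\beta_v$. It commutes with $M$, $JMJ$ and $\ell^\infty(\Gamma)$. For $b\in\cU(B)$, put $\bar b=(b^*)\op\in N_0$. We claim that
\begin{gather}
\|x\zeta\|\leq\sqrt2\|x\|_2\quad\text{and}\quad\|JxJ\zeta\|\leq\sqrt2\|x\|_2\quad\text{for all}\;\;x\in M\;,\label{eq.normal}\\
b\bar b\zeta=\zeta\quad\text{and}\quad vJvJU_v\zeta=\zeta\;.\label{eq.inv}
\end{gather}
Indeed, \eqref{eq.normal} follows from Lemma \ref{lem.half} and $J\eta_t=\eta_t$. Since $p_1$ is bimodular, $\|v\xi_tv^*-\xi_t\|\to0$ for all $v\in\cN_M(B)$. For $v=b$, this gives the first formula of \eqref{eq.inv}. The automorphism $\operatorname{Ad}v\circ\beta_v$ of $N$ is implemented by $\xi\mapsto v\xi v^*$ on $p_1\cH^{\rho_t}$, and canonically by $vJvJU_v$ on $\rL^2(N)$. So the second formula follows from the Powers-St{\o}rmer inequality.

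Let $e\in\ell^\infty(\Gamma)$ be the indicator function of a point. Then $exe=eE_A(x)$ for all $x\in M$. Since $\bar b$ commutes with $M$ and $e$, \eqref{eq.inv} gives $\vphi(beb^*)=\vphi(e)$. Given $n$, the assumption $B\not\prec_MA$ provides $b_1,\ldots,b_n\in\cU(B)$ with $\|E_A(b_i^*b_j)\|_2\leq1/n$ for $i\neq j$. Put $T=n^{-1}\sum_ib_ieb_i^*$. By \eqref{eq.normal},
$$m(e)^2=\vphi(T)^2\leq\vphi(T^2)=\frac1{n^2}\sum_{i,j}\vphi\bigl(b_ie\,E_A(b_i^*b_j)b_j^*\bigr)\leq\frac{2\sqrt2}{n}\;.$$
So $m$ vanishes on $c_0(\Gamma)$.

Assume that $f$ satisfies \eqref{eq.right}. Let $\cE$ be the closed linear span of the vectors $xJyJ\zeta$, $x,y\in M$. By \eqref{eq.normal}, $M$ and $JMJ$ act normally on $\cE$. Let $F$ be the compression of $f$ to $\cE$. It commutes with $JAJ$.

Fix $h\in\Gamma$ and put $f'=Ju_hJfJu_h^*J-f=f(\,\cdot\,h)-f$. By \eqref{eq.right},
$$f'u_kJu_lJ\zeta=u_kJu_lJ\,f'(k\,\cdot\,l^{-1})\zeta=0\quad\text{for all}\;\;k,l\in\Gamma\;.$$
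Since $f'$ commutes with $A$ and $JAJ$, it vanishes on $\cE$. Hence $F$ commutes with $Ju_hJ$ for all $h$, and thus with $JMJ$.

Take $T=xfy$ with $x,y\in M$, and take $v\in\cN_M(B)$. By \eqref{eq.inv}, $v\zeta=U_v^*Jv^*J\zeta$. Therefore,
$$\vphi(v^*Tv)=\langle xFy\,Jv^*J\zeta,Jv^*J\zeta\rangle=\langle xFy\zeta,\zeta\rangle=\vphi(T)\;.$$
So $\vphi(vT)=\vphi(Tv)$ for all such $T$ and $v$. By regularity and \eqref{eq.normal}, this equality extends to all $v\in M$. In particular, $\vphi(u_k^*fu_k)=\vphi(f)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.betti}}

\begin{proof}[Proof of Theorem \ref{thm.betti}]
Assume that $B\not\prec_MA$ and take $m$ as in Lemma \ref{lem.mean}. The affine action of $\Gamma$ on $\ell^2_\R(\Gamma)$ defined by $c$ extends to a continuous action on the compact space $Z=[-\infty,\infty]^\Gamma$. For fixed $h$, the vector $c(gh)-c(g)=g\cdot c(h)$ tends to zero coordinatewise as $g\to\infty$. So $F\circ c$ satisfies \eqref{eq.right} for every $F\in C(Z)$. Hence $\nu(F)=m(F\circ c)$ is an invariant probability measure on $Z$.

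A closed ball of $\ell^2_\R(\Gamma)$ is compact in $Z$. It has infinitely many disjoint translates, because $c$ is unbounded. So it has $\nu$-measure zero, and we get
\begin{equation}\label{eq.escape}
m\bigl(\{g\mid\|c(g)\|\leq R\}\bigr)=0\quad\text{for all}\;\;R>0\;.
\end{equation}

Define $\mu_g\in\operatorname{Prob}(\Gamma)$ by $\mu_g=|c(g)|^2/\|c(g)\|^2$, with an arbitrary choice if $c(g)=0$. Since $\|c(kgh)-k\cdot c(g)\|\leq\|c(k)\|+\|c(h)\|$, we have $\|\mu_{kgh}-k\cdot\mu_g\|_1\to0$ as $\|c(g)\|\to\infty$. For $\phi\in\ell^\infty(\Gamma)$, put $f_\phi(g)=\int\phi\,d\mu_g$. By \eqref{eq.escape},
$$m\bigl(|f_\phi(k\,\cdot\,h)-f_{\phi(k\,\cdot\,)}|\bigr)=0\quad\text{for all}\;\;k,h\in\Gamma\;.$$
So $f_\phi$ satisfies \eqref{eq.right}, and $\phi\mapsto m(f_\phi)$ is a left invariant mean on $\Gamma$. This contradicts the non-amenability of $\Gamma$.
\end{proof}

\section{Some Schur multipliers on fine hyperbolic graphs}\label{sec.schur}

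Let $\cX$ be the vertex set of a countable connected simplicial graph. We assume that $\cX$ is \emph{hyperbolic}: for some integer $\delta\geq1$, any two points of a geodesic triangle with the same image in the comparison tripod are at distance at most $\delta$. We also assume that $\cX$ is \emph{uniformly fine}: for every $L$, the number of circuits of length at most $L$ through an edge is bounded, uniformly in the edge. Trees are examples.

Fix a vertex $o$. Write $|x|=d(o,x)$ and $(x|y)=\frac12(|x|+|y|-d(x,y))$. Lemma \ref{lem.thin} below is a form of the conical thinness of \cite{Da}. The bounds in parts 2 and 3 of Lemma \ref{lem.schur} are due to Ozawa \cite{Oz} for graphs of bounded degree, and he points out that they extend to uniformly fine graphs. We give proofs, since we also need the intermediate steps.

\begin{lemma}\label{lem.thin}
There is an integer $L$ with the following property. Call two edges \emph{close} if they are equal or lie on a common circuit of length at most $L$. Then every edge of a side of a geodesic triangle is close to an edge of another side.
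\end{lemma}

\begin{proof}
Let the triangle have vertices $x,y,w$. Let $e$ be an edge of $[x,y]$ that is not on the other sides. It joins the spheres of radius $i$ and $i+1$ around $x$. Call an edge \emph{crossing} if it joins these two spheres. Every circuit has an even number of crossing edges. So it suffices to find a closed path of bounded length that traverses $e$ once and whose other crossing edges lie on the other two sides.

Extend $e$ along $[x,y]$ by $\delta$ in both directions, stopping at $x$ or $y$ if necessary. Join the two endpoints to the corresponding vertices on the other sides, by geodesics of length at most $\delta$ (trivial ones at $x$ and $y$). These geodesics have no crossing edges.

If the two new vertices lie on the same side, join them along that side. Otherwise, both are within $2\delta+1$ of the center of the tripod. Move them towards $w$, to corresponding vertices between $3\delta+1$ and $3\delta+2$ beyond the center, stopping at $w$ if necessary. Join these by a geodesic of length at most $\delta$. This geodesic is trivial or stays at distance at least $i+1$ from $x$, so it has no crossing edges.
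\end{proof}

For every $x$, fix a geodesic $[o,x]$. Let $T(x)$ consist of $o$ and the endpoints of all edges that are close to an edge of $[o,x]$. Put $\ell_x(w)=|x|-d(x,w)$. We have the following three properties.
\begin{enumerate}
\item[(T1)] The number of vertices of $T(x)$ on a sphere around $o$ is uniformly bounded. For $w\in T(x)$, we have $|w|-2L\leq\ell_x(w)\leq|w|$.
\item[(T2)] Every geodesic from $x$ to $y$ meets $T(x)\cap T(y)$.
\item[(T3)] If $j+L+1<(x|y)$, then on any geodesic from $o$ to $y$, the vertex at distance $j$ from $o$ belongs to $T(x)$.
\end{enumerate}
Property (T1) holds by uniform fineness and because $T(x)$ lies within distance $L$ of $[o,x]$. For (T2), take the last vertex of the geodesic that is in $T(x)$. Either it equals $y$, or the next edge is close to an edge of $[o,y]$. For (T3), the edge following the given vertex cannot be close to an edge of $[x,y]$, because $d(o,[x,y])\geq(x|y)$.

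\begin{lemma}\label{lem.schur}
There is a constant $C$ such that the following kernels on $\cX\times\cX$ have the stated bounds on their Schur norm.
\begin{enumerate}
\item The kernel $1[(x|y)\geq\theta]$ has norm at most $C$, for all $\theta\in\frac12\Z$.
\item The kernel $1[d(x,y)=n]$ has norm at most $C(n+1)$, for all $n\geq0$.
\item The kernel $r^{d(x,y)}$ has norm at most $C$, for all $0<r<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
1.\ We may assume that $\theta>0$. We always have $\ell_x(w)+\ell_y(w)\leq2(x|y)$, with equality if $w$ lies on a geodesic from $x$ to $y$. We claim that $(x|y)\geq\theta$ if and only if there is a $w\in T(x)\cap T(y)$ with
$$\theta\leq|w|\leq\theta+4L+2\quad\text{and}\quad\ell_x(w)+\ell_y(w)\geq2\theta\;.$$
The condition is clearly sufficient. If $\theta\leq(x|y)\leq\theta+2L+2$, take $w$ from (T2) and use (T1). If $(x|y)>\theta+2L+2$, take the vertex of $[o,y]$ at distance $\lceil\theta\rceil+L$ from $o$ and use (T3) and (T1).

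List the vertices of $T(x)$ in this annulus as $w_1(x),w_2(x),\ldots$. By the claim and (T1), the set $\{(x|y)\geq\theta\}$ is a union of boundedly many sets of the form
$$\{(x,y)\mid w_i(x)=w_j(y)\;,\;\ell_x(w_i(x))=a\;,\;\ell_y(w_j(y))=a'\}\;.$$
Each of these has an indicator function of Schur norm at most $1$. Now use inclusion-exclusion.

2.\ Decompose according to the $2n+1$ possible values of $|x|-|y|$. Each piece is block diagonal, and its blocks are restrictions of kernels $1[(x|y)=\theta]$.

3.\ By part 1, we can write $1[2(x|y)\geq k]=\langle\alpha_k(x),\beta_k(y)\rangle$ with uniformly bounded vectors. We may assume that $\alpha_k(x)=\beta_k(x)=0$ when $k>2|x|$. Then
$$r^{d(x,y)}=(1-r)\sum_{k\in\Z}\bigl\langle r^{|x|-k/2}\alpha_k(x),r^{|y|-k/2}\beta_k(y)\bigr\rangle\;,$$
and $(1-r)\sum_{k\leq2|x|}r^{2|x|-k}=1$.
\end{proof}

When $\Gamma$ acts on the graph $\cX$, we put $|g|=|go|$. The next lemma is proved as in \cite[Lemma 4.1]{PV09}.

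\begin{lemma}\label{lem.cutoff}
For every $R$, there are $R'>R$ and $\psi:\Gamma\to[0,1]$ such that $\psi(g)=1$ if $|g|\leq R$, $\psi(g)=0$ if $|g|>R'$, and $\|\m_\psi\|\leq C+1$.
\end{lemma}

\begin{proof}
Put $\psi(g)=r^{|g|}$ for $R<|g|\leq R'$. By Lemma \ref{lem.schur},
$$\|\m_\psi\|\leq C+C\sum_{n\leq R}(1-r^n)(n+1)+C\sum_{n>R'}r^n(n+1)\;.$$
Choose $r$ close to $1$ and then $R'$ large.
\end{proof}

\section{Groups acting on fine hyperbolic graphs}

An action on $\cX$ is \emph{non-elementary} if there are $a_1,a_2\in\Gamma$ such that $n\mapsto a_i^no$ is a quasi-geodesic for $i=1,2$, and $\sup_{n,k\in\Z}(a_1^no|a_2^ko)<\infty$.

\begin{theorem}\label{thm.graph}
Assume that $\Gamma$ acts non-elementarily on a uniformly fine hyperbolic graph $\cX$. Then $B\prec_MA\rtimes\operatorname{Stab}p$ for some vertex $p\in\cX$.
\end{theorem}

\subsection{A criterion for orthogonality to $B$}

In this subsection, $\Gamma$ is arbitrary. For $T\in\BB(\rL^2(M))$, let $\tn T$ be the supremum of $|\vphi(yTy')|$ over all hyperstates $\vphi$ and all $y,y'$ in the unit ball of $M$. For a bounded function $K:\Gamma\times\Gamma\to\mathbb C$ and $x\in M_0$, define the operator
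$$K[x]=\sum_gK(g,\,\cdot\,)\,x_gu_g\;.$$
Write $K=K(g,s)$ and put $t=g^{-1}s$. Any two of the variables $g,s,t$ determine the third. We denote by $\|K\|_{g,s}$, $\|K\|_{g,t}$ and $\|K\|_{s,t}$ the Schur norm of $K$ as a kernel in the indicated variables.

\begin{lemma}\label{lem.three}
The number $\tn{K[x]}$ is bounded by each of $\|K\|_{g,s}\|x\|_2$, $\|K\|_{g,t}\|x\|_2$ and $\|K\|_{s,t}\|x\|$.
\end{lemma}

\begin{proof}
Suppose that $K=\sum_l\alpha_l(g)\beta_l(s)$ with $\sum_l|\alpha_l|^2\leq\kappa^2$ and $\sum_l|\beta_l|^2\leq1$. Since $x$ has finite support, we may assume that the sum is finite. Put $x^l=\alpha_l\cdot x\in M_0$. Then $K[x]=\sum_l\beta_lx^l$, so that $K[x]^*K[x]\leq\sum_l(x^l)^*x^l$. The right hand side belongs to $M$ and has trace at most $\kappa^2\|x\|_2^2$. The first bound follows from the Cauchy-Schwarz inequality.

The second bound is symmetric, with $K[x]=\sum_lx^l\beta_l$. If $K=\sum_l\alpha_l(s)\beta_l(t)$, then $K[x]=\sum_l\alpha_lx\beta_l$, which gives the third bound.
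\end{proof}

For $f,h\in\ell^\infty(\Gamma)$, put
$$K_{f,h}(g,s)=\bigl(f(s)-f(g)\bigr)\bigl(h(t)-h(g^{-1})\bigr)\;.$$
With the notation $x\cdot h=\sum_gh(g^{-1})x_gu_g$, we have the operator identity
\begin{equation}\label{eq.cotlar}
fxh=(f\cdot x)h+f(x\cdot h)-f\cdot x\cdot h+K_{f,h}[x]\;.
\end{equation}

\begin{proposition}\label{prop.criterion}
Let $\cF\subset\ell^\infty(\Gamma)$ be a unital $*$-subalgebra that is invariant under left translation, and whose norm closure has no invariant state. Let $x_n\in M_0$ be a bounded sequence such that, for all $f,h\in\cF$ and $k\in\Gamma$,
\begin{equation}\label{eq.hyp}
\|(f(\,\cdot\,k)-f)\cdot x_n\|_2\to0\quad\text{and}\quad\tn{K_{f,h}[x_n]}\to0\;.
\end{equation}
Then $\|E_B(x_n)\|_2\to0$.
\end{proposition}

\begin{proof}
Assume the contrary. After rescaling and passing to a subsequence, we have $\|x_n\|\leq1$ and $|\tau(b_n^*x_n)|\geq\alpha>0$ for some $b_n\in\cU(B)$. Let $\cA_0$ be the $*$-algebra spanned by $M_0\cF$ and let $\cA$ be its norm closure. Taking limits along a free ultrafilter, define the positive functional
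$$\psi(T)=\lim_n\bigl(\langle T\hat x_n,\hat x_n\rangle+\langle T\widehat{x_n^*},\widehat{x_n^*}\rangle\bigr)\;,$$
where $\hat x$ denotes $x$ viewed in $\rL^2(M)$. We claim that
\begin{equation}\label{eq.overlap}
\alpha\leq2\vphi\bigl((1-T)^2\bigr)^{1/2}+3\psi(T^2)^{1/2}
\end{equation}
for every $B$-central hyperstate $\vphi$ and every self-adjoint contraction $T\in\cA_0$.

Write $T=\sum_im_if_i$ with $m_i\in M_0$ and $f_i\in\cF$. Then also $T=\sum_j\bar f_jm_j^*$. By \eqref{eq.cotlar},
$$Tx_nT=y_nT+Ty_n'-y_n''+\sum_{i,j}m_iK_{f_i,\bar f_j}[x_n]m_j^*\;,$$
where
$$y_n=\sum_im_i(f_i\cdot x_n)\;,\quad y_n'=\sum_j(x_n\cdot\bar f_j)m_j^*\;,\quad y_n''=\sum_{i,j}m_i(f_i\cdot x_n\cdot\bar f_j)m_j^*\;.$$
These elements belong to $M_0$. We have $\|y_n\|_2=\|T\hat x_n\|$ and $\|y_n'\|_2=\|T\widehat{x_n^*}\|$. The first condition in \eqref{eq.hyp} gives $\|\widehat{y_n''}-T\widehat{y_n'}\|\to0$. Using the Cauchy-Schwarz inequality and the second condition, we get
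$$\lim_n|\vphi(b_n^*Tx_nT)|\leq\lim_n\bigl(\|y_n\|_2+\|y_n'\|_2+\|y_n''\|_2\bigr)\leq3\psi(T^2)^{1/2}\;.$$
On the other hand, $x_n-Tx_nT=(1-T)x_n+Tx_n(1-T)$. Since $\vphi$ is $B$-central,
$$|\tau(b_n^*x_n)-\vphi(b_n^*Tx_nT)|\leq2\vphi\bigl((1-T)^2\bigr)^{1/2}\;.$$
This proves \eqref{eq.overlap}.

View $\vphi$ and $\psi$ as normal functionals on $\cA^{**}$. By the Kaplansky density theorem, \eqref{eq.overlap} holds for the support projection $T\in\cA^{**}$ of $(\vphi-\psi)_+$. In $\rL^2(\cA^{**})$, the Powers-St{\o}rmer inequality gives
\begin{equation}\label{eq.fidelity}
\langle\xi_\vphi,\xi_\psi\rangle\geq\tfrac12\bigl(\vphi(1)+\psi(1)-\|\vphi-\psi\|\bigr)=\vphi(1-T)+\psi(T)\geq\frac{\alpha^2}{13}\;.
\end{equation}

Let $q\in M_r^{**}\subset\cA^{**}$ be the central projection of $M_r^{**}$ with $M_r^{**}q=M$. This defines a normal embedding $\iota:M\to q\cA^{**}q$, with $\iota(x)=xq$ for $x\in M_r$. Fix a $B$-central hyperstate $\vphi$. Then $\vphi(q)=1$.

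For $v\in\cN_M(B)$, also $\vphi(v^*\,\cdot\,v)$ is a $B$-central hyperstate. Approximating $v$ in $\|\cdot\|_2$ by contractions in $M_r$, we see that its restriction to $\cA$ is implemented by the positive vector $\iota(v)\xi_\vphi\iota(v)^*$. Let $\xi$ be the element of minimal norm in the closed convex hull of these vectors. By \eqref{eq.fidelity}, $\xi\neq0$. By uniqueness, $\xi$ commutes with $\iota(\cN_M(B))$, and hence with $\iota(M)$. Since $\xi=q\xi q$, we get $u_g\xi=\xi u_g$ for all $g\in\Gamma$. So $\xi$ defines a non-zero invariant positive functional on the closure of $\cF$, which is a contradiction.
\end{proof}

\subsection{Two algebras of boundary functions}

We now assume the hypotheses of Theorem \ref{thm.graph}. We view a function $f$ on $\cX$ as a function on $\Gamma$, by $f(g)=f(go)$.

Let $\cF_1$ be the algebra of bounded functions $f$ on $\cX$ for which there are $\kappa,\eps>0$ with
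$$|f(p)-f(q)|\leq\kappa e^{-\eps(p|q)}\quad\text{for all}\;\;p,q\in\cX\;.$$
Let $\cF_2$ be the unital algebra generated by the functions $d(\,\cdot\,,p)-d(\,\cdot\,,q)$, $p,q\in\cX$. These take finitely many values, so $\cF_2$ contains the indicator functions of their level sets. Both algebras are $\Gamma$-invariant $*$-algebras.

\begin{lemma}\label{lem.nomean}
The closures of $\cF_1$ and $\cF_2$ have no invariant state.
\end{lemma}

\begin{proof}
Take $a_1,a_2$ as in the definition of a non-elementary action. Call $U\subset\cX$ \emph{$i$-small} if $\sup\{(p|a_i^no)\mid p\in U,n\in\Z\}<\infty$. Since $(p|go)+(g^{-1}p|g^{-1}o)=|g|$, an $i$-small set satisfies $a_i^nU\cap U=\emptyset$ for $|n|$ large. So an invariant state vanishes on every positive function with $i$-small support. It therefore suffices to find, in each algebra, positive functions $f_1,f_2$ such that $f_i$ has $i$-small support and $\inf(f_1+f_2)>0$.

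For small $\eps>0$, there is a symmetric function $\varrho$ on $\cX\times\cX$ that satisfies the triangle inequality and $\frac12e^{-\eps(p|q)}\leq\varrho(p,q)\leq e^{-\eps(p|q)}$, see \cite[Section 5]{Vai}. Put $3\eta=\inf_{n,k}\varrho(a_1^no,a_2^ko)>0$. In $\cF_1$, take $f_i(p)=(\inf_n\varrho(p,a_i^no)-\eta)_+$.

In $\cF_2$, take the indicator functions of the sets
$$U_i=\{p\mid(p|a_i^{N}o)\leq|a_i^N|/2\;\;\text{and}\;\;(p|a_i^{-N}o)\leq|a_i^N|/2\}\;,$$
with $N$ large. By stability of quasi-geodesics, $|a_i^N|-(a_i^{\pm N}o|a_i^{\pm n}o)$ is bounded for $n\geq N\geq0$. By hyperbolicity, $U_i$ is thus $i$-small for $N$ large. Since $(a_1^{\pm N}o|a_2^{\pm N}o)$ is bounded for all choices of signs, hyperbolicity also gives $U_1\cup U_2=\cX$ for $N$ large.
\end{proof}

\begin{lemma}\label{lem.long}
Let $x_n\in M_0$ be a bounded sequence with $x_n$ supported in $\{g\mid|g|\geq n\}$. Then $\|E_B(x_n)\|_2\to0$.
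\end{lemma}

\begin{proof}
We verify \eqref{eq.hyp} for $\cF_1$. The first condition holds because $(go|gko)\geq|g|-|k|$. For the second, fix $f,h\in\cF_1$ with a common exponent $\eps$. By Lemma \ref{lem.three}, it suffices to prove the following for large $n$. The function $1[|g|=n]K_{f,h}$ is a sum of boundedly many terms, each of which has one of the three Schur norms bounded by $e^{-\eps n/4}$ times a fixed polynomial in $n$. Indeed, these bounds are summable in $n$.

We treat $\chi K_{f,h}$, where $\chi=1[|g|=n\,,\,|s|\geq|t|]$. The symmetry $(g,s,t)\mapsto(g^{-1},t,s)$ exchanges $f$ and $h$. It turns the remaining part into the one where $|s|>|t|$, to which the same argument applies.

All three Schur norms of $\chi$ are polynomially bounded, by Lemma \ref{lem.schur}. Indeed, when $|g|=n$, the condition $|s|\geq|t|$ is equivalent to $(go|so)\geq n/2$, and also to $(g^{-1}o|to)\leq n/2$. Moreover,
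$$\chi=\sum_{i=0}^n1[d(s^{-1}o,t^{-1}o)=n]\;1[|s|-|t|=i]\;.$$

Put $j=\lfloor n/4\rfloor$ and assume that $j+L+1<n/2$. Fix an enumeration of $\cX$. For $|g|=n$, let $q(g)$ be the first vertex $q$ with $|q|=j$ and $d(q,go)=n-j$. Let $q_1(s),q_2(s),\ldots$ be the vertices of $T(so)$ at distance $j$ from $o$, in increasing order. By (T1), their number is bounded. Put
$$\pi_i=1[d(q_i(s),go)=n-j]\quad\text{and}\quad\chi_i=\chi\,\pi_i\prod_{l<i}(1-\pi_l)\;,$$
with $\pi_i=0$ when $q_i(s)$ is not defined. By (T3), $\chi=\sum_i\chi_i$, and $q(g)=q_i(s)$ whenever $\chi_i=1$. Note that $d(q_i(s),go)=d(s^{-1}q_i(s),t^{-1}o)$. So $\|\chi_i\|_{g,s}$ and $\|\chi_i\|_{s,t}$ are polynomially bounded, by Lemma \ref{lem.schur}. We have
\begin{align*}
\chi K_{f,h}={}&\chi\,\bigl(f(q(g))-f(g)\bigr)\bigl(h(t)-h(g^{-1})\bigr)\\
&+\sum_i\chi_i\,\bigl(f(s)-f(q_i(s))\bigr)h(t)-\sum_i\chi_i\,\bigl(f(s)-f(q_i(s))\bigr)h(g^{-1})\;.
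\end{align*}
Here $(q(g)|go)=j$, and $(q_i(s)|so)\geq j-L$ by (T1). So each difference of values of $f$ is a function of a single variable that is $O(e^{-\eps n/4})$. Estimate the three expressions on the right in $\|\cdot\|_{g,t}$, $\|\cdot\|_{s,t}$ and $\|\cdot\|_{g,s}$, respectively.
\end{proof}

For a finite set $V\subset\cX$, put $S_V=\{g\mid gV\cap V\neq\emptyset\}$. This is a finite union of cosets of vertex stabilizers.

\begin{lemma}\label{lem.short}
Let $R>0$ and let $x_n\in M_0$ be a bounded sequence supported in $\{g\mid|g|\leq R\}$. If $\|1_{S_V}\cdot x_n\|_2\to0$ for every finite $V\subset\cX$, then $\|E_B(x_n)\|_2\to0$.
\end{lemma}

\begin{proof}
We verify \eqref{eq.hyp} for $\cF_2$. Fix $f,h\in\cF_2$ and $k\in\Gamma$. The function $h(t)$ is a polynomial in functions of the form
$$d(so,gp)-|s|=|gp|-2(gp|so)\;.$$
For $|g|\leq R$, the product $(gp|so)$ takes finitely many values. So $\|1[|g|\leq R]K_{f,h}\|_{g,s}<\infty$, by Lemma \ref{lem.schur}. By Lemma \ref{lem.three}, it now suffices to find a finite $V$ such that $f(gk)=f(g)$ and $K_{f,h}(g,\,\cdot\,)=0$ whenever $|g|\leq R$ and $g\notin S_V$.

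Suppose that there is no such $V$. Take counterexamples $g_n$ along an exhaustion of $\cX$. Then $g_np$ and $g_n^{-1}p$ leave every finite set, for each $p\in\cX$. Fix a free ultrafilter, and let ``eventually'' refer to it.

For sequences of vertices, write $(p_n)\sim(q_n)$ if geodesics $[p_n,q_n]$ eventually avoid every given edge. Each edge is close to only finitely many edges. So, by Lemma \ref{lem.thin}, this relation does not depend on the choice of geodesics and is an equivalence relation. Distinct constant sequences are inequivalent. Every bounded sequence $(p_n)$ is equivalent to a constant one: take the last vertex of $[o,p_n]$ that is eventually constant.

We claim that if $(p_n)\sim v$, then for every $q\in\cX$,
\begin{equation}\label{eq.gate}
d(q,p_n)=d(q,v)+d(v,p_n)\quad\text{eventually}\;.
\end{equation}
Let $W$ be the finite set consisting of $q$ and the endpoints of the edges close to an edge of $[q,v]$. The last vertex of $[q,p_n]$ in $W$ is eventually a constant $w$. All later edges are close to edges of $[v,p_n]$. So $w\sim(p_n)\sim v$, and hence $w=v$. This proves \eqref{eq.gate}. In particular, every function in $\cF_2$ eventually takes the same value at $p_n$ as at $v$.

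Take $v,v'\in\cX$ with $(g_no)\sim v$ and $(g_n^{-1}o)\sim v'$. For each $p$, the geodesic $g_n[o,p]$ leaves every finite set. So $(g_np)\sim v$, and similarly $(g_n^{-1}p)\sim v'$. In particular, $f(g_nk)=f(g_n)$ eventually. So there are $s_n$ with $K_{f,h}(g_n,s_n)\neq0$ eventually. Put $p_n=s_no$. Then $(p_n)\not\sim v$ and $(g_n^{-1}p_n)\not\sim v'$.

Since $(g_nv')\not\sim(p_n)$, a geodesic from $g_nv'$ to $p_n$ eventually passes through a fixed vertex $q$. Applying \eqref{eq.gate} to $q$ and $(g_nv')$, we get
$$d(g_nv',p_n)\geq d(g_nv',v)+d(v,p_n)\quad\text{eventually}\;.$$
The same argument for $g_n^{-1}$ gives $d(v,p_n)\geq d(v,g_nv')+d(g_nv',p_n)$. Hence $g_nv'=v$ eventually, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm.graph}}

\begin{proof}[Proof of Theorem \ref{thm.graph}]
Assume that the conclusion fails. By Section \ref{sec.intertwine}, there are $b_n\in\cU(B)$ with $\|1_{S_V}\cdot b_n\|_2\to0$ for every finite $V\subset\cX$. Take contractions $b_n'\in M_0$ with $\|b_n-b_n'\|_2\to0$.

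By Lemma \ref{lem.long}, there is an $R$ such that $\|E_B(x)\|_2\leq1/2$ for all $x\in M_0$ with $\|x\|\leq C+2$ and support in $\{g\mid|g|>R\}$. Take $\psi$ as in Lemma \ref{lem.cutoff} and put $x_n=\m_\psi(b_n')$. Then $\|E_B(b_n'-x_n)\|_2\leq1/2$. On the other hand, $\|E_B(x_n)\|_2\to0$ by Lemma \ref{lem.short}. This contradicts $\|E_B(b_n')\|_2\to1$.
\end{proof}

\section{Factors with unique Cartan subalgebra}

\begin{definition}\label{def.P}
Let $\cP$ be the family of finite direct products of groups $\Gamma$ of the following three types.
\begin{enumerate}
\item $\bet(\Gamma)>0$.
\item $\Gamma$ is not virtually cyclic and is hyperbolic relative to a finite family of proper subgroups.
\item $\Gamma=\Gamma_1*_\Sigma\Gamma_2$, where $[\Gamma_1:\Sigma]\geq3$, $[\Gamma_2:\Sigma]\geq2$, and some finite intersection of conjugates of $\Sigma$ is finite.
\end{enumerate}
\end{definition}

Groups of type 3 are those of \cite{Io12}. They include the family $\cG$ of \cite[Definition 5.1]{PV09}, in which $\Gamma_1$ is non-amenable and $\Sigma$ is amenable.

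\begin{theorem}\label{thm.main}
Let $\Gamma\in\cP$.
\begin{enumerate}
\item Let $\Gamma\actson(A,\tau)$ be a trace preserving action such that $M=A\rtimes\Gamma$ is a factor. Every amenable regular von Neumann subalgebra $B\subset M$ satisfies $B\prec_MA$.
\item Let $\Gamma\actson(X,\mu)$ be a free ergodic p.m.p.\ action and let $t>0$. Then $(\rL^\infty(X)\rtimes\Gamma)^t$ has a unique Cartan subalgebra, up to unitary conjugacy.
\end{enumerate}
\end{theorem}

\begin{proof}
1.\ For groups of type 1, this is Theorem \ref{thm.betti}.

A group of type 2 acts on a fine hyperbolic graph with finite edge stabilizers and finitely many orbits of edges \cite{Bo}. So this graph is uniformly fine, and the action is non-elementary (see \cite{Os06}). A group of type 3 acts non-elementarily on its Bass-Serre tree. In both cases, Theorem \ref{thm.graph} gives a vertex $p$ with $z(\operatorname{Stab}p)\neq0$.

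The orbit of $p$ is infinite and the trace is finite. So the projections $u_gz(\operatorname{Stab}p)u_g^*$, $g\in\Gamma/\operatorname{Stab}p$, are not mutually orthogonal. By \eqref{eq.z}, there is a vertex $q\neq p$ such that $\Lambda=\operatorname{Stab}p\cap\operatorname{Stab}q$ satisfies $z(\Lambda)\neq0$.

For type 2, the group $\Lambda$ is finite. Indeed, it permutes the finitely many geodesics from $p$ to $q$, and edge stabilizers are finite. For type 3, $\Lambda$ is contained in a conjugate of $\Sigma$. So the central projection $z(\Sigma)$ equals $1$. By \eqref{eq.z}, we find a finite subgroup $\Lambda'$ with $z(\Lambda')=1$. In both cases, $B$ embeds into the crossed product of $A$ by a finite group. Hence $B\prec_MA$.

Finally, let $\Gamma=\Gamma_1\times\cdots\times\Gamma_n$, with each $\Gamma_i$ of one of the three types. Put $\widehat\Gamma_i=\prod_{j\neq i}\Gamma_j$. Writing $M=(A\rtimes\widehat\Gamma_i)\rtimes\Gamma_i$, we get $z(\widehat\Gamma_i)\neq0$. Since $\widehat\Gamma_i$ is normal, this projection is central and so equals $1$. By \eqref{eq.z}, $z(\{e\})=1$.

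2.\ Amplification gives a bijection between the unitary conjugacy classes of Cartan subalgebras of a II$_1$ factor and those of its amplifications. So we may assume that $t=1$. Now apply part 1 and \cite[Theorem A.1]{Po01}.
\end{proof}

\subsection{Proof of Corollaries \ref{cor.betti} and \ref{cor.none}}

\begin{proof}[Proof of Corollary \ref{cor.betti}]
If both Betti numbers vanish, there is nothing to prove. Otherwise, Theorem \ref{thm.main} applies to one of the two groups. So the orbit equivalence relations satisfy $\mathcal R(\Lambda\actson Y)\cong\mathcal R(\Gamma\actson X)^t$. By \cite{Ga}, $\bet(\Lambda)=\bet(\Gamma)/t$. For the last statement, take the two actions to be equal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.none}]
Let $B$ be a Cartan subalgebra of the factor $M=Q\,\overline\ot\,\rL(\Gamma)$. Applying Theorem \ref{thm.main} to the trivial action on $Q$, we get $B\prec_MQ$. Passing to relative commutants \cite[Lemma 3.5]{Va07}, we get $\rL(\Gamma)\prec_MB$. This is impossible, since $\rL(\Gamma)$ is of type II$_1$ and $B$ is abelian.
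\end{proof}

\end{document}
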